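# Global rotating Euler and Navier–Stokes flows for data with a weight of order 1+

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global existence and sharp $t^{-1}$ decay for the 3D Euler–Coriolis equations when the data are small in $H^{11}$ and in $\langle x\rangle^{-\sigma}H^4$, for some $\sigma>1$. We assume no symmetry and no bounds on iterated vector fields. The decay estimate is false for $\sigma=1$. The same smallness threshold works for the Navier–Stokes–Coriolis equations with any viscosity in $[0,1]$, and the inviscid limit holds uniformly in time.

## 1. Results

We study
$$\partial_tu+u\cdot\nabla u+e_3\times u+\nabla\pi=\nu\Delta u,\qquad \operatorname{div}u=0,\qquad u(0)=u_0,\tag{1}$$
on $\mathbb R^3$, with $0\le\nu\le1$. These are the equations, in the co-rotating frame, for perturbations of the rigid rotation $\frac12e_3\times x$.

### Previous results

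* Guo, Pausader and Widmayer [GPW], building on [GHPW], proved global existence, $t^{-1}$ decay and scattering for $\nu=0$ and small **axisymmetric** data. They use about $10^7$ derivatives and many powers of the scaling field $S$.
* Ren and Tian [RT] removed the symmetry for $\nu=0$. With $\bar\Omega$ the generator of rotations about $e_3$, they assume smallness of
$$\|u_0\|_{H^{M_1}}+\sum_{a+b\le M_2}\|S^a\bar\Omega^bu_0\|_{L^2}+\||x|^{1+\beta_0}u_0\|_{L^2},\tag{2}$$
and state that $M_1=M_2=10^6$ and $\beta_0=10^{-2}$ suffice. The middle term has coefficients of size $|x|^{M_2}$.
* Ko [Ko] obtained a threshold independent of $\nu$ for **axisymmetric** data, and the inviscid limit on finite time intervals. He mentions the non-axisymmetric viscous case as a further direction.

To my knowledge these are the strongest results available.

### New results

Set
$$\|f\|_{X_\sigma}=\|f\|_{H^{11}}+\sum_{|\gamma|\le4}\|\langle x\rangle^\sigma\partial^\gamma f\|_{L^2}.$$

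**Theorem 1.** *Let $\sigma>1$ and $\delta>0$. There are $\varepsilon_0,C>0$ such that, for every $\nu\in[0,1]$ and every divergence-free $u_0$ with $\varepsilon:=\|u_0\|_{X_\sigma}\le\varepsilon_0$, problem (1) has a unique solution $u^\nu\in C([0,\infty);H^{11})$. It has the following properties.*

*(a) For all $t\ge0$,*
$$\|u^\nu(t)\|_{W^{1,\infty}}\le C\varepsilon\langle t\rangle^{-1},\qquad \|u^\nu(t)\|_{H^{10}}\le C\varepsilon,\qquad \|u^\nu(t)\|_{H^{11}}\le C\varepsilon\langle t\rangle^{C\varepsilon}.$$

*(b) There is a solution $u_{\rm lin}$ of the linearized inviscid equation with*
$$\|u^0(t)-u_{\rm lin}(t)\|_{L^2}\le C\varepsilon^2\langle t\rangle^{-1+\delta}.$$

*(c) The inviscid limit is uniform in time:*
$$\sup_{t\ge0}\|u^\nu(t)-e^{\nu t\Delta}u^0(t)\|_{L^2}\le C\varepsilon\nu^{1/2-\delta},\qquad \sup_{t\ge0}\|u^\nu(t)-u^0(t)\|_{L^\infty}\le C\varepsilon\nu^{2/5}.$$

**Corollary 2.** *Let $\beta>0$, and let $M\ge11$ be an integer with $M>4+4/\beta$. Then Theorem 1 holds with $\varepsilon=\|u_0\|_{H^M}+\||x|^{1+\beta}u_0\|_{L^2}$.*

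So the middle term of (2) can be deleted altogether, $M_1=405$ suffices when $\beta_0=10^{-2}$, and the conclusion holds uniformly in $\nu$.

The condition $\sigma>1$ is optimal for the decay estimate, however many derivatives are assumed.

**Proposition 3.** *Let $\nu=0$, $n\in\mathbb N$ and $\|f\|_*=\sum_{|\gamma|\le n}\|\langle x\rangle\partial^\gamma f\|_{L^2}$. There are no $\varepsilon_0,C>0$ such that all divergence-free Schwartz data with $\|u_0\|_*\le\varepsilon_0$ give global solutions satisfying $\|u(t)\|_{L^\infty}\le C\|u_0\|_*\langle t\rangle^{-1}$.*

I do not claim that global existence itself fails for $\sigma\le1$, or that the index $11$ is optimal. Nor do I claim that $X_\sigma$ contains every element of the particular anisotropic spaces used in [GPW, Ko].

### Method and credit

We use the helical decomposition (see [W]) and the Beltrami cancellation, whose importance for (1) was discovered in [RT]. We also use normal forms [Sh] and space-time resonances [GMS]. The idea of writing a symbol as a combination of the phase and its gradient appears in [PS]. Symmetrization was used for the related $\beta$-plane equation in [PW].

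There are two new steps.

1. An exact division formula for the symbol of the nonlinearity (Lemma 7) holds at all frequencies, including the degenerate ones. It lets us propagate a single weight by an $L^2$ energy estimate, with slow growth.
2. We recover sharp decay without propagating any stronger weight. The linear kernel has size $t^{-1}$ only near a plane and a line (Lemma 4), and the solution has little energy near any translate of these sets (Lemma 5).

## 2. Notation

Fix $\theta$, and decrease $\delta$ if necessary, so that
$$\max\{\tfrac5{11},\tfrac32-\sigma\}<\theta<\tfrac12,\qquad 2\delta<\theta-\tfrac5{11}.\tag{3}$$
Implicit constants may depend on $\sigma,\theta,\delta$, but never on $\nu$ or on time. We write $x=(x_h,x_3)$, $D=-i\nabla$ and $\|\cdot\|_r=\|\cdot\|_{L^r}$.

Let $\mathbb P$ be the Leray projector. For $\mu=\pm$ put
$$\Pi_\mu(\xi)=\tfrac12\Big(\mathbb P(\xi)+\mu\frac{i\xi\times}{|\xi|}\Big),\qquad \Lambda_\mu(\xi)=\mu\frac{\xi_3}{|\xi|},\qquad u_\mu=\Pi_\mu(D)u.$$
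The $\Pi_\mu$ are mutually orthogonal projections with sum $\mathbb P$, and $\operatorname{curl}u_\mu=\mu|\nabla|u_\mu$.

Let $Lu=\mathbb P(e_3\times u)$. For divergence-free $u$ we have $\operatorname{curl}(e_3\times u)=-\partial_3u$, so $Lu_\mu=-i\Lambda_\mu(D)u_\mu$. Equation (1) becomes
$$\mathcal Lu=-N(u,u),\qquad \mathcal L=\partial_t+L-\nu\Delta,\qquad N(u,v)=\mathbb P(u\cdot\nabla v).$$
Its linear propagator is $E(t)=e^{\nu t\Delta}\sum_\mu e^{it\Lambda_\mu(D)}\Pi_\mu(D)$.

Let $P_K$, $K\in2^{\mathbb Z}$, be radial Littlewood–Paley projections to $K/2\le|\xi|\le2K$. Let $\tilde\varphi\in C_c^\infty(1/4,4)$ equal $1$ on $[1/2,2]$. Define
$$w(x)=|x_3|^{-\theta}+|x_h|^{-\theta},\qquad \|F\|_{r,w}=\sup_{z\in\mathbb R^3}\|w(\cdot-z)F\|_r,$$
$$\|F\|_B=\sum_K\|P_KF\|_\infty,\qquad \|F\|_{B^1}=\sum_K\langle K\rangle\|P_KF\|_\infty,\qquad \|F\|_Z=\sum_K\langle K\rangle K^{3-\theta}\|P_KF\|_{1,w}.$$
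Note that $\|FG\|_{1,w}\le\|F\|_2\|G\|_{2,w}$.

A multiplier that obeys Mikhlin bounds and is localized to a dyadic annulus has an integrable kernel. By translation invariance it is bounded for $\|\cdot\|_r$ and $\|\cdot\|_{r,w}$, uniformly in the annulus. We use this without comment.

At time $t$ we measure localization by
$$\widehat{\mathcal J_\mu F}=|\xi|e^{it\Lambda_\mu}\nabla_\xi\big(e^{-it\Lambda_\mu}\widehat F\big).$$

We use two classical one-dimensional estimates [St, Ch. VIII §1 and Ch. IX §1].

* *Van der Corput.* If $|\phi''|\ge\lambda$ on an interval, then $|\int e^{i\phi}a|\lesssim\lambda^{-1/2}(\|a\|_\infty+\|a'\|_1)$. If instead $\phi'$ is monotone and $|\phi'|\ge\lambda$, the same holds with $\lambda^{-1}$.
* *Hörmander.* If $\phi$ is real and smooth and $\partial_y\partial_z\phi\ne0$ on the support of $a\in C_c^\infty(\mathbb R^2)$, then $h\mapsto\int e^{it\phi(y,z)}a(y,z)h(z)\,dz$ has norm $O(\langle t\rangle^{-1/2})$ on $L^2(\mathbb R)$. The bound is uniform in compact smooth families.

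## 3. Two linear estimates

**Lemma 4.** *For $t\ge0$ we have $\|E(t)F\|_{B^1}\lesssim\langle t\rangle^{-1}\|F\|_Z$. Moreover $\|F\|_Z\lesssim\|F\|_{X_\sigma}$.*

*Proof.* Integration over spheres gives
$$\mathcal K(t,x):=\int e^{ix\cdot\xi+it\xi_3/|\xi|}\tilde\varphi(|\xi|)\,d\xi=4\pi\int\tilde\varphi(\rho)\rho^2\,\frac{\sin\ell(\rho)}{\ell(\rho)}\,d\rho,\qquad \ell(\rho)=|te_3+\rho x|.$$
We claim that
$$|\mathcal K(t,x)|\lesssim\langle t\rangle^{-1}\big(\langle x_3\rangle^{-1/2}+\langle x_h\rangle^{-1/2}\big)\le\langle t\rangle^{-1}w(x).\tag{4}$$
For $|t|\le1$ the kernel is uniformly Schwartz, and $\mathcal K(-t,x)=\mathcal K(t,-x)$. So let $t\ge1$.

Suppose first that $|x|\le t/100$. Then $\ell\sim t$, and the amplitude $\tilde\varphi\rho^2/\ell$ has supremum and variation $O(1/t)$. Also
$$\ell'=\frac{tx_3+\rho|x|^2}{\ell},\qquad \ell''=\frac{t^2|x_h|^2}{\ell^3}\ge0.$$
If $t|x_3|\ge8|x|^2$, then $|\ell'|\gtrsim|x_3|$. Otherwise $|x_3|\le0.08|x|$, so $\ell''\sim|x|^2/t\gtrsim|x_3|$. In both cases van der Corput and the trivial bound give $|\mathcal K|\lesssim t^{-1}\langle x_3\rangle^{-1/2}$.

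Suppose next that $|x|>t/100$. Write $\ell^2=h^2+z^2$ with $h=t|x_h|/|x|$ and $z=\rho|x|+tx_3/|x|$. For every interval $I$,
$$\Big|\int_I\frac{\sin\sqrt{h^2+z^2}}{\sqrt{h^2+z^2}}\,dz\Big|\lesssim\langle h\rangle^{-1/2}.$$
Indeed, for $h\ge1$ the substitution $z=h\sinh y$ gives $\int\sin(h\cosh y)\,dy$, and the second derivative test applies. For $h\le1$, bound the part $|z|\le1$ trivially and use the first derivative test on the rest. Since $\tilde\varphi\rho^2$ has bounded variation, we get $|\mathcal K|\lesssim|x|^{-1}\langle h\rangle^{-1/2}\lesssim t^{-1}\langle x_h\rangle^{-1/2}$. This proves (4).

At frequency $K$ the kernel is $K^3\mathcal K(t,Kx)=O(\langle t\rangle^{-1}K^{3-\theta}w(x))$. The heat flow is a contraction on $L^\infty$, so the first assertion follows.

For the second, integration in $x_h$ and (3) give
$$\sup_{a\in\mathbb R}\int|x_3-a|^{-2\theta}\langle x\rangle^{-2\sigma}dx\lesssim\sup_a\int|x_3-a|^{-2\theta}\langle x_3\rangle^{2-2\sigma}dx_3<\infty.$$
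The same holds with $x_1$ in place of $x_3$, and $|x_h|^{-\theta}\le|x_1|^{-\theta}$. By Cauchy–Schwarz, $\|F\|_{1,w}\lesssim\|\langle x\rangle^\sigma F\|_2$. Hence $\|P_KF\|_{1,w}\lesssim\langle K\rangle^{-4}\|F\|_{X_\sigma}$, which can be summed. ∎

**Lemma 5.** *For $\mu=\pm$ and all $t$,*
$$\|P_KF\|_{2,w}\lesssim K^\theta\min\big\{\|P_KF\|_2,\ \langle t\rangle^{-\theta}(\|F\|_2+\|\mathcal J_\mu F\|_2)\big\}.$$

*Proof.* By scaling take $K=1$. Write $\Lambda=\Lambda_\mu$ and $\operatorname{Tr}_j(G)=\sup_a\|G\|_{L^2(\{x_j=a\})}$. Splitting at $|x_j-a|=r$ and optimizing in $r$ gives
$$\||x_j-a|^{-\theta}G\|_2\lesssim\operatorname{Tr}_j(G)^{2\theta}\|G\|_2^{1-2\theta}.\tag{5}$$
Bernstein's inequality gives $\operatorname{Tr}_j(P_1F)\lesssim\|P_1F\|_2$, and the first bound follows.

For the second bound we prove the following claim. Every $\xi^0\ne0$ has a neighbourhood such that, for smooth $\psi$ supported there and $g$ supported in $\{|x|\le R\}$ with $R\ge1$,
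$$\operatorname{Tr}_j\big(e^{it\Lambda(D)}\psi(D)g\big)\lesssim R\langle t\rangle^{-1/2}\|g\|_2\tag{6}$$
holds for $j=3$ and for at least one $j\in\{1,2\}$. We apply Plancherel on the plane $x_j=a$ in three situations. Below, $\tilde g$ denotes a partial Fourier transform of $g$.

*(i) $\partial_j^2\Lambda(\xi^0)\ne0$.* Van der Corput in $\xi_j$ bounds the trace by $\langle t\rangle^{-1/2}\|g\|_{L^1_{x_j}L^2}\lesssim\langle t\rangle^{-1/2}R^{1/2}\|g\|_2$.

*(ii) $\partial_j\partial_l\Lambda(\xi^0)\ne0$ for some $l\ne j$.* Let $m$ be the third index. The Fourier transform of the trace is a constant times
$$\int e^{-iy_l\xi_l}\Big(\int e^{it\Lambda(\xi)}\psi(\xi)\,e^{ia\xi_j}\tilde g(\xi_j,y_l,\xi_m)\,d\xi_j\Big)dy_l.$$
Apply Hörmander's estimate in $(\xi_l,\xi_j)$ for fixed $\xi_m$ and $y_l$. Minkowski's inequality then gives the bound $\langle t\rangle^{-1/2}\|g\|_{L^1_{x_l}L^2}$, which suffices.

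*(iii) $j=3$ and $\xi^0_h=0$.* Since $\psi(D)$ is bounded for $\operatorname{Tr}_3$, we may replace $\psi$ by a slightly larger cutoff that is a smooth function of $s=|\xi_h|^2$ and $\xi_3$. The Fourier transform of the trace is a constant times
$$\int e^{-iy_h\cdot\xi_h}\Big(\int e^{it\mu\xi_3(s+\xi_3^2)^{-1/2}}\psi(s,\xi_3)\,e^{ia\xi_3}\tilde g(y_h,\xi_3)\,d\xi_3\Big)dy_h.$$
The phase is smooth across $s=0$, where its mixed derivative in $(s,\xi_3)$ has modulus $|\xi_3|^{-3}$. For radial functions $d\xi_h=\pi\,ds$. Hörmander's estimate therefore gives the bound $\langle t\rangle^{-1/2}\|g\|_{L^1_{x_h}L^2_{x_3}}\lesssim\langle t\rangle^{-1/2}R\|g\|_2$.

These situations cover the claim. We have $\partial_3\Lambda=\mu|\xi_h|^2/|\xi|^3$ and $\partial_j\Lambda=-\mu\xi_3\xi_j/|\xi|^3$ for $j=1,2$. By homogeneity, $\nabla\partial_j\Lambda\ne0$ wherever $\partial_j\Lambda\ne0$.

If $\xi_h^0\ne0$, this settles $j=3$. It also settles any $j\in\{1,2\}$ with $\xi_j^0\ne0$, unless $\xi_3^0=0$, in which case $\partial_3\partial_j\Lambda(\xi^0)\ne0$. If $\xi_h^0=0$, use (iii) for $j=3$ and (i) for $j=1$.

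Now use (5), (6), the inequality $|x_h|^{-\theta}\le|x_j|^{-\theta}$ for $j=1,2$, and a finite partition of unity. For $g$ supported in $\{|x|\le R\}$ we obtain
$$\|e^{it\Lambda(D)}\tilde\varphi(|D|)g\|_{2,w}\lesssim R^{2\theta}\langle t\rangle^{-\theta}\|g\|_2.$$
Finally take $g=e^{-it\Lambda(D)}P_1F$, which satisfies $\|\langle x\rangle g\|_2\lesssim\|F\|_2+\|\mathcal J_\mu F\|_2$. Split it over the unit ball and the dyadic shells. The sum converges because $2\theta<1$. ∎

## 4. The structure of the nonlinearity

### 4.1 Bilinear operators

Throughout, $k=p+q$. For a symbol $a$ with values in the bilinear maps $\mathbb C^3\times\mathbb C^3\to\mathbb C^3$, put
$$\widehat{T_a(F,G)}(k)=(2\pi)^{-3}\int a(p,q)[\widehat F(p),\widehat G(q)]\,dp.$$
Let $c>0$ be a small absolute constant, fixed in Lemma 7. Cover the set $\{0<|q|\le2|p|,\ k\ne0\}$ by its three subsets
$$\Gamma_1:\ |q|\le2c|p|,\qquad \Gamma_2:\ |k|\le2c|p|,\qquad \Gamma_3:\ |q|,|k|\ge c|p|.$$
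Use coordinates $(p,\eta)$, where $\eta=q$ on $\Gamma_1$ and $\eta=k$ on $\Gamma_2$ and $\Gamma_3$. On each region, let $\mathcal S$ be the class of symbols with
$$|\partial_p^\alpha\partial_\eta^\gamma a|\lesssim_{\alpha,\gamma}|p|^{-|\alpha|}|\eta|^{-|\gamma|}\quad\text{for all }\alpha,\gamma.$$

This class is closed under products, and under inversion of scalar symbols that are bounded away from zero. It contains $|q|/|p|$, $|k|/|p|$, and all smooth $0$-homogeneous functions of $p$, of $q$ or of $k$. We also use the following consequence of the mean value theorem.

**(V)** If $a(p,\eta)$ is homogeneous of degree $r$, is smooth up to $\eta=0$, and vanishes there, then $a\in|\eta||p|^{r-1}\mathcal S$.

Call a symbol *admissible* if it is a sum of three smooth symbols on $\{p,q,k\ne0\}$, the $i$-th of which is supported in $\Gamma_i$ and belongs to $\mathcal S$ there.

**Lemma 6.** *Let $a$ be admissible, and let $F_K$ have spectrum in $K/2\le|\xi|\le2K$. Then*
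$$\|T_a(F,G)\|_2\lesssim\min\{\|F\|_B\|G\|_2,\ \|F\|_2\|G\|_B\},\tag{7}$$
$$\|T_a(F_K,G)\|_Z\lesssim\langle K\rangle K^{3-\theta}\min\Big\{\|F_K\|_{2,w}\|G\|_2,\ \|F_K\|_2\sum_{K'\lesssim K}\|P_{K'}G\|_{2,w}\Big\},\tag{8}$$
$$\|T_a(F_K,G)\|_{B^1}\lesssim\langle K\rangle K^{3/4}\|F_K\|_4\|G\|_B.\tag{9}$$

*Proof.* Treat each region separately. The output $T_a(F_K,G)$ has frequencies $\lesssim K$, and on $\Gamma_1$ they are $\sim K$. We may discard all pieces $P_{K'}G$ except those with $K'\lesssim K$ on $\Gamma_1$, and those with $K'\sim K$ on $\Gamma_2$ and $\Gamma_3$.

Expand $\tilde\varphi(|p|/K)a(p,\eta)$ in a Fourier series $\sum_{n\in\mathbb Z^3}e^{in\cdot p/(2K)}a_n(\eta)$ on the cube $[-2\pi K,2\pi K]^3$. Then $|\partial^\gamma a_n|\lesssim\langle n\rangle^{-4}|\eta|^{-|\gamma|}$, uniformly in $K$. With $F_K^n=F_K(\cdot+n/(2K))$ we get, componentwise,
$$T_a(F_K,G)=\sum_nF_K^n\cdot a_n(D)G\quad\text{on }\Gamma_1,\qquad T_a(F_K,G)=\sum_na_n(D)(F_K^nG)\quad\text{on }\Gamma_2,\Gamma_3.$$
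The operator $a_n(D)$ has $L^2$ norm $O(\langle n\rangle^{-4})$. Each of its dyadic pieces has a kernel of $L^1$ norm $O(\langle n\rangle^{-4})$.

Hölder's inequality now bounds $\|P_{K_0}T_a(F_K,G)\|_{1,w}$ by the minimum in (8), and $\|P_{K_0}T_a(F_K,G)\|_4$ by $\|F_K\|_4\|G\|_B$. Summing over $K_0\lesssim K$ gives (8) and, with Bernstein's inequality, (9).

In the same way $\|T_a(P_KF,G)\|_2\lesssim\|P_KF\|_\infty\|G\|_2$, which gives the first bound in (7). For the second, on $\Gamma_1$ we have $\|T_a(P_KF,G)\|_2\lesssim\|P_KF\|_2\|G\|_B$, and these pieces are almost orthogonal. On $\Gamma_2$ and $\Gamma_3$ we sum the bounds $\|F\|_2\sum_{K'\sim K}\|P_{K'}G\|_\infty$ over $K$. ∎

### 4.2 The division formula

Fix signs $\mu_0,\mu_1,\mu_2$ and put $\lambda_1=\mu_1|p|$, $\lambda_2=\mu_2|q|$. For $f,g\in\mathbb C^3$ let $f'=\Pi_{\mu_1}(p)f$ and $g'=\Pi_{\mu_2}(q)g$. The corresponding helical component of $N(F,G)+N(G,F)$ has symbol
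$$m[f,g]=i\Pi_{\mu_0}(k)\big((f'\cdot q)g'+(g'\cdot p)f'\big)=(\lambda_1-\lambda_2)\,\Pi_{\mu_0}(k)(f'\times g').\tag{10}$$
The second equality is the Beltrami cancellation. It follows from $\lambda_1f'=ip\times f'$, $\lambda_2g'=iq\times g'$ and $\Pi_{\mu_0}(k)k=0$.

Define the phase and the normalized difference of group velocities by
$$\Phi=\Lambda_{\mu_1}(p)+\Lambda_{\mu_2}(q)-\Lambda_{\mu_0}(k),\qquad V=\lambda_1\lambda_2\big(\nabla\Lambda_{\mu_1}(p)-\nabla\Lambda_{\mu_2}(q)\big).$$

**Lemma 7.** *If $c$ is small enough, then on each $\Gamma_i$ and for all signs,*
$$m=A\cdot V+i\Phi\,b,\qquad A=(A_1,A_2,A_3)\in\mathcal S,\qquad b\in|p|\mathcal S,$$
*and $b$ is a scalar multiple of $m$.*

*Proof.* Let $n_\xi=e_3-\xi_3\xi/|\xi|^2$ and
$$\zeta_\xi=e_3\cdot n_\xi=|n_\xi|^2=1-\Lambda_\pm(\xi)^2.$$
Then $\nabla\Lambda_\mu(\xi)=n_\xi/(\mu|\xi|)$, so $V=\lambda_2n_p-\lambda_1n_q\in|p|\mathcal S$. Put $r=\lambda_2/\lambda_1\in\mathcal S$. Expanding the right-hand sides verifies the identities
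$$(\lambda_1-\lambda_2)\zeta_q=\big(r(e_3-n_p)-n_q\big)\cdot V,\qquad r(\lambda_1-\lambda_2)\zeta_p=\big(e_3-n_q-rn_p\big)\cdot V.\tag{11}$$

Let $\mathcal I$ be the set of symbols $A\cdot V$ with $A\in\mathcal S$. By (10) and (11), $m\zeta_q\in\mathcal I$ in every case. It suffices to find a scalar $\Xi\in\mathcal S$ such that
$$m\,\Xi\in\mathcal I\qquad\text{and}\qquad \Xi+\Phi^2\gtrsim1,$$
because then
$$m=\frac{m\,\Xi}{\Xi+\Phi^2}+\Phi\,\frac{m\,\Phi}{\Xi+\Phi^2}.$$
Write $y_1=\Lambda_{\mu_1}(p)$, $y_2=\Lambda_{\mu_2}(q)$ and $y_0=\Lambda_{\mu_0}(k)$. All three lie in $[-1,1]$.

*Case 1: $\Gamma_1$ and $\mu_0=\mu_1$.* Take $\Xi=\zeta_q$. Since $\Phi=y_2+O(c)$, we have $\Xi+\Phi^2=1+O(c)$.

*Case 2: $\Gamma_1$ and $\mu_0=-\mu_1$.* The matrix $\Pi_{\mu_0}(p+q)\Pi_{\mu_1}(p)$ vanishes at $q=0$. By (V) and the first formula in (10), $m\in|q|\mathcal S=r(\lambda_1-\lambda_2)\mathcal S$. Hence $m\zeta_p\in\mathcal I$ by (11). Take $\Xi=\zeta_p+\zeta_q$. Then
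$$\Xi+\Phi^2=(1-y_1^2)+(1-y_2^2)+(2y_1+y_2)^2+O(c),$$
and the main term has no zero on $[-1,1]^2$.

*Case 3: $\Gamma_2$ and $\mu_1=-\mu_2$.* Here $y_1=y_2+O(c)$. Take $\Xi=\zeta_q$. Then
$$\Xi+\Phi^2=(1-y_2^2)+(2y_2-y_0)^2+O(c),$$
and again the main term has no zero on $[-1,1]^2$.

*Case 4: $\Gamma_2$ and $\mu_1=\mu_2$.* Both $\lambda_1-\lambda_2$ and $V$ vanish at $k=0$, so $m,V\in|k|\mathcal S$ by (V). Therefore $m|V|^2/|k|^2\in\mathcal I$. Take $\Xi=\zeta_q+|V|^2/|k|^2$.

Since $\nabla\Lambda_{\mu_1}$ is even and $p=-q+k$, Taylor's formula gives
$$V=|q|^2\nabla^2\Lambda_{\mu_1}(-q)\,k+O(c|k|).$$
For vertical $q$, the matrix $|q|^2\nabla^2\Lambda_{\mu_1}(-q)$ equals $\pm\operatorname{diag}(1,1,0)$. Thus $|V|/|k|=|k_h|/|k|+O(c+\zeta_q^{1/2})$. Also $|\Phi|=|k_3|/|k|+O(c)$. Consequently
$$|V|^2/|k|^2+\Phi^2=1+O(c+\zeta_q^{1/2}).$$
This gives the lower bound when $\zeta_q$ is small. Otherwise use $\Xi\ge\zeta_q$.

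Fix $c$ small enough for Cases 1–4.

*Case 5: $\Gamma_3$.* Here $1/r\in\mathcal S$, so (11) allows $\Xi=\zeta_p+\zeta_q$. If $\Xi=0$, then $p$, $q$ and $k$ are vertical, so $\Phi$ is an odd integer. Hence $\Xi+\Phi^2>0$. The region is compact modulo dilations, so the lower bound is uniform. ∎

### 4.3 Decomposition of the quadratic terms

Choose a smooth $\chi$ on $(0,\infty)$ with $\chi(s)+\chi(1/s)=1$ and $\chi(s)=0$ for $s\ge2$. We consider expressions
$$\mathcal C=\sum_{\mu_0,\mu_1,\mu_2}T_{\chi(|q|/|p|)\,\tau\,m}(u_{\mu_1},u_{\mu_2}),\tag{12}$$
where $\tau$ is a scalar symbol, possibly depending on the signs, that belongs to $\mathcal S$ on each region. By symmetrization in the two inputs, $\tau=1$ gives $\mathcal C=N(u,u)$.

In the next lemma, $\mathsf T(F,G)$ denotes a finite sum of operators with admissible, time-independent symbols. They are applied to components of the indicated arguments. Thus $u$ stands for $u_\pm$, $h$ for $h_\pm$, and $\mathcal Ju$ for the components of $\mathcal J_\pm u_\pm$.

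**Lemma 8.** *Let $u\in C([0,T];H^{11})$ solve (1), with $\mathcal J_\mu u_\mu(t)\in L^2$. Then $\mathcal C=\mathcal LQ+\mathcal G+\mathcal R$, where $Q$ is divergence-free and*
$$Q=\mathsf T(|\nabla|u,u),\qquad \mathcal R=\sum_{h\in\{\nu\Delta u,\,N(u,u)\}}\big(\mathsf T(|\nabla|h,u)+\mathsf T(|\nabla|u,h)\big).$$
*The term $\mathcal G$ has the two representations*
$$\mathcal G=\mathsf T(|\nabla|u,u),\qquad t\mathcal G=\mathsf T(\mathcal Ju,|\nabla|u)+\mathsf T(|\nabla|u,\mathcal Ju)+\mathsf T(|\nabla|u,u).\tag{13}$$
*Moreover $\mathcal G=\sum_K\mathcal G_K$, where $\mathcal G_K$ satisfies (13) with $u$ replaced by $P_Ku$ in every first argument.*

*Proof.* Use a smooth homogeneous partition of unity subordinate to the $\Gamma_i$. By Lemma 7, each symbol in (12) equals $A\cdot V+i\Phi b$, with $A$ and $b/|p|$ admissible. Define
$$Q=\sum T_b(u_{\mu_1},u_{\mu_2}),\qquad \mathcal G=\sum T_{A\cdot V}(u_{\mu_1},u_{\mu_2}),$$
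where the sums run over the signs. Define $\mathcal G_K$ by inserting $P_K$ in the first argument.

Put $h^*=\nu\Delta u-N(u,u)$, so that $\partial_tu_\mu=i\Lambda_\mu(D)u_\mu+h^*_\mu$. The symbol $b$ takes values in the range of $\Pi_{\mu_0}(k)$. Hence
$$\sum T_{i\Phi b}(u_{\mu_1},u_{\mu_2})=\mathcal LQ+\nu\Delta Q-\sum\big(T_b(h^*_{\mu_1},u_{\mu_2})+T_b(u_{\mu_1},h^*_{\mu_2})\big).$$
Since $\nu\Delta Q=\sum T_{b|k|^2/|p|^2}(\nu\Delta u_{\mu_1},u_{\mu_2})$, the remainder has the stated form.

The first formula in (13) holds because $V\in|p|\mathcal S$. For the second, write the two inputs as $e^{it\Lambda_{\mu_1}}\hat f$ and $e^{it\Lambda_{\mu_2}}\hat g$. Let $\Psi=\Lambda_{\mu_1}(p)+\Lambda_{\mu_2}(k-p)$. At fixed $k$ we have $V=\lambda_1\lambda_2\nabla_p\Psi$, so
$$t\int e^{it\Psi}(A\cdot V)[\hat f(p),\hat g(q)]\,dp=i\int e^{it\Psi}\operatorname{div}_p\big(\lambda_1\lambda_2A[\hat f(p),\hat g(k-p)]\big)\,dp.$$

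Derivatives that fall on $\hat f$ or $\hat g$ give the first two terms of $t\mathcal G$. The derivative at fixed $k$ is $\partial_p-\partial_\eta$ on $\Gamma_1$, and $\partial_p$ on $\Gamma_2$ and $\Gamma_3$. In each case it maps $|p||q|\mathcal S$ into $|p|\mathcal S$, which gives the third term.

To justify the integration by parts, cut off near $q=0$ and near infinity. The errors are bounded by the integral of $|p||\hat f(p)||\hat g(q)|\in L^1(dp)$ over the cutoff regions, so they tend to zero. ∎

## 5. Proof of Theorem 1

### Step 0. Local theory

The Coriolis term is skew-symmetric and commutes with derivatives, so the classical energy method [MB, Ch. 3] applies unchanged. There is a unique maximal solution in $C_tH^{11}$. It satisfies
$$\|u(t)\|_{H^{11}}\le\|u_0\|_{H^{11}}\exp\Big(C\int_0^t\|\nabla u\|_\infty\,ds\Big),\tag{14}$$
with $C$ independent of $\nu$, and it continues as long as this bound stays finite.

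We also need the qualitative fact that $\langle x\rangle\nabla u$ is bounded in $H^3$ on compact time intervals. Let $\rho=\langle x\rangle/(1+\kappa\langle x\rangle)$ with $\kappa>0$, so that $|\nabla\rho|\le1$. Set $e=\sum_{1\le|\gamma|\le4}\|\rho\,\partial^\gamma u\|_2^2$, and pair $\partial^\gamma$ of (1) with $\rho^2\partial^\gamma u$.

The pressure contributes at most $2\|\rho\,\partial^\gamma u\|_2\|\partial^\gamma\pi\|_2$, and $\nabla\pi\in C_tH^{10}$. The viscosity contributes at most $\nu\|\partial^\gamma u\|_2^2$. The transport and commutator terms are $O(1+e)$, with constants depending on $\|u\|_{H^{11}}$. Thus $e'\lesssim1+e$ uniformly in $\kappa$, and we let $\kappa\to0$. This justifies the weighted computations below.

### Step 1. The bootstrap

Assume that on $[0,T]$
$$\|u(t)\|_{B^1}\le\varepsilon_1\langle t\rangle^{-1},\qquad \varepsilon_1=C_0\varepsilon.\tag{15}$$
The constant $C_0\ge1$ will be chosen later, and $\varepsilon_1$ is small. Implicit constants in Steps 1–3 do not depend on $C_0$.

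By (14) and the product estimate for $N(u,u)=\mathbb P\operatorname{div}(u\otimes u)$,
$$\|u\|_{H^{11}}\lesssim\varepsilon\langle t\rangle^{C\varepsilon_1}\le\varepsilon\langle t\rangle^{\delta/2},\qquad \|N(u,u)\|_{H^{10}}\lesssim\varepsilon\langle t\rangle^{-1+\delta/2}.\tag{16}$$

The viscous term obeys a similar bound:
$$\|\nu\Delta u\|_{H^9}\lesssim\varepsilon\langle t\rangle^{-1+\delta}.\tag{17}$$
For $t\le2$ this follows from (16). For $t\ge2$, use Duhamel's formula from time $t/2$ together with
$$\|\nu\Delta E(s)\|_{H^{10}\to H^9}\lesssim\min(s^{-1},s^{-1/2}).$$
This gives the bound $\varepsilon t^{-1+\delta/2}\log t$, which implies (17).

### Step 2. Propagation of one weight

Define
$$Su=x\cdot\nabla u-u,\qquad \Omega_ju=(e_j\times x)\cdot\nabla u-e_j\times u\quad(j=1,2,3).$$
These operators generate dilations and rotations. They commute with $\Pi_\mu(D)$ and satisfy the Leibniz rule for $N$. Moreover $S$ commutes with $L$, and $\Omega_j$ commutes with $\Delta$.

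The fields $\Omega_1$ and $\Omega_2$ do not commute with $L$. We correct them by setting
$$J_j=\Omega_j+tM_j,\qquad M_j=\sum_\mu\tau_{j,\mu}(D)\Pi_\mu(D),\qquad \tau_{j,\mu}(\xi)=-i(e_j\times\xi)\cdot\nabla\Lambda_\mu(\xi).$$
The symbols $\tau_{j,\mu}$ are smooth and $0$-homogeneous. On the range of $\Pi_\mu$ we have $J_j=e^{it\Lambda_\mu(D)}\Omega_je^{-it\Lambda_\mu(D)}$, so $J_j$ commutes with $\mathcal L$.

Put
$$Y(t)=\|u\|_2+\|Su\|_2+\sum_j\|J_ju\|_2,$$
so that $Y(0)\lesssim\varepsilon$. Apply the identity $|\xi|^2|\nabla\hat f|^2=|\xi\cdot\nabla\hat f|^2+|\xi\times\nabla\hat f|^2$ to the components of $\hat f=e^{-it\Lambda_\mu}\hat u_\mu$. It gives
$$\|\mathcal J_\mu u_\mu\|_2+\sup_K\|\mathcal J_\mu P_Ku_\mu\|_2\lesssim Y.\tag{18}$$

For any expression (12), Lemma 8, (7) and (15)–(18) yield
$$\|Q\|_{H^1}\lesssim\varepsilon\varepsilon_1\langle t\rangle^{-1+\delta},\qquad \|\mathcal R\|_2\lesssim\varepsilon\varepsilon_1\langle t\rangle^{-2+\delta},\qquad \|\mathcal G\|_2\lesssim\varepsilon_1\langle t\rangle^{-2}Y.\tag{19}$$
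For $\nabla Q$ we used $k/|p|\in\mathcal S$. For $\mathcal G$ we used the first formula in (13) when $t\le1$, and the second when $t\ge1$.

The commuted equations are
$$\mathcal LSu=-N(u,Su)-N(Su,u)-2\nu\Delta u,$$
$$\mathcal LJ_ju=-N(u,J_ju)-N(J_ju,u)+t\,\mathcal C_j,$$
where
$$\mathcal C_j=N(M_ju,u)+N(u,M_ju)-M_jN(u,u).$$
After symmetrization, $\mathcal C_j$ has the form (12) with $\tau=\tau_{j,\mu_1}(p)+\tau_{j,\mu_2}(q)-\tau_{j,\mu_0}(k)$.

Write $\mathcal C_j=\mathcal LQ_j+\mathcal G_j+\mathcal R_j$ by Lemma 8, and set $v_j=J_ju-tQ_j$. Then
$$\mathcal Lv_j+N(u,v_j)=-N(J_ju,u)-tN(u,Q_j)-Q_j+t\mathcal G_j+t\mathcal R_j.$$
By (15) and (19), the right side has $L^2$ norm
$$\lesssim\varepsilon_1\langle t\rangle^{-1}Y+\varepsilon\langle t\rangle^{-1+\delta}.$$
By (17), the same bound holds for $\mathcal LSu+N(u,Su)$.

For divergence-free $v$ we have $\operatorname{Re}\langle Lv+N(u,v),v\rangle=0$, and the viscosity has a favourable sign. Also $t\|Q_j\|_2\lesssim\varepsilon\langle t\rangle^\delta$. The energy inequalities for $u$, $Su$ and $v_j$ therefore give
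$$Y(t)\lesssim\varepsilon\langle t\rangle^\delta+\varepsilon_1\int_0^t\frac{Y(s)}{\langle s\rangle}\,ds.$$
For small $\varepsilon_1$, Gronwall's lemma yields
$$Y(t)\lesssim\varepsilon\langle t\rangle^\delta.\tag{20}$$
By Lemma 5, (16), (18) and (20),
$$\|P_Ku_\mu\|_{2,w}\lesssim\varepsilon\langle t\rangle^\delta K^\theta\min\{\langle t\rangle^{-\theta},\langle K\rangle^{-11}\}.\tag{21}$$

### Step 3. Sharp decay

Apply Lemma 8 to $N(u,u)$ itself. Then $\mathcal L(u+Q)=-\mathcal G-\mathcal R$, so for $0\le t_0\le t$,
$$u(t)=E(t-t_0)\big(u(t_0)+Q(t_0)\big)-Q(t)-\int_{t_0}^tE(t-s)(\mathcal G+\mathcal R)(s)\,ds.\tag{22}$$

*The term $\mathcal G$.* Use the first representation in (13) and the second bound in (8). With (16) and (21), this gives
$$\|\mathcal G_K(s)\|_Z\lesssim\langle K\rangle K^{3-\theta}\cdot K\|P_Ku\|_2\cdot\varepsilon K^\theta\langle s\rangle^{\delta-\theta}\lesssim\varepsilon^2\langle s\rangle^{2\delta-\theta}\,\langle K\rangle K^4\,\langle K\rangle^{-11}.$$

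Now use the second representation in (13). In each of its three terms, put the factor carrying $|\nabla|$ in $\|\cdot\|_{2,w}$ and the other factor in $L^2$. By (8), (18), (20) and (21),
$$s\|\mathcal G_K(s)\|_Z\lesssim\langle K\rangle K^{3-\theta}\cdot Y\cdot\varepsilon K^{1+\theta}\langle s\rangle^{\delta-\theta}\lesssim\varepsilon^2\langle s\rangle^{2\delta-\theta}\,\langle K\rangle K^4.$$

For $0<a\le1$, splitting the sum at $K=a^{-1/11}$ shows that
$$\sum_K\langle K\rangle K^4\min\{a,\langle K\rangle^{-11}\}\lesssim a^{6/11}.\tag{23}$$
Taking $a=\langle s\rangle^{-1}$, we obtain
$$\|\mathcal G(s)\|_Z\lesssim\varepsilon^2\langle s\rangle^{2\delta-\theta-6/11}.$$

*The term $\mathcal R$.* Both choices of $h$ in Lemma 8 satisfy $\|h\|_{H^9}\lesssim\varepsilon\langle s\rangle^{-1+\delta}$. Decompose the first argument dyadically, put $h$ in $L^2$, and put $u$ in $\|\cdot\|_{2,w}$. By (8), (21) and (23),
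$$\|\mathcal R(s)\|_Z\lesssim\varepsilon^2\langle s\rangle^{2\delta-1}\sum_K\langle K\rangle K^4\Big(\langle K\rangle^{-9}\langle s\rangle^{-\theta}+\min\{\langle s\rangle^{-\theta},\langle K\rangle^{-11}\}\Big)\lesssim\varepsilon^2\langle s\rangle^{2\delta-1-6\theta/11}.$$
By (3), the exponents in the bounds for $\mathcal G$ and $\mathcal R$ are both less than $-1$.

*The boundary terms.* The first estimate for $\mathcal G_K$ applies equally to $Q$, and gives $\|Q(0)\|_Z\lesssim\varepsilon^2$. Interpolating between (15) and (16) gives $\|P_Ku\|_4\lesssim\varepsilon_1\langle K\rangle^{-11/2}$. Hence by (9),
$$\|Q(t)\|_{B^1}\lesssim\sum_K\langle K\rangle K^{7/4}\|P_Ku\|_4\|u\|_B\lesssim\varepsilon_1^2\langle t\rangle^{-1}.$$

*Closing the bootstrap.* For every $\kappa>0$ we have $\int_0^t\langle t-s\rangle^{-1}\langle s\rangle^{-1-\kappa}ds\lesssim\langle t\rangle^{-1}$. Lemma 4 and (22) with $t_0=0$ therefore give
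$$\|u(t)\|_{B^1}\le C_1(\varepsilon+\varepsilon_1^2)\langle t\rangle^{-1},$$
with $C_1$ independent of $C_0$, $\nu$ and $T$. Enlarge $C_1$ so that $C_1\ge1$ and $\|u_0\|_{B^1}\le C_1\varepsilon$.

Choose $C_0=4C_1$, and then take $\varepsilon_0$ small. This improves (15) by a factor of $2$. The norm $\|u(t)\|_{B^1}$ is continuous in $t$, because $H^{11}\subset B^1$. So (15) holds on the whole interval of existence, and the solution is global by (14). This proves the first and third bounds in (a).

### Step 4. Scattering and the $H^{10}$ bound

From (19), (20) and (22),
$$\|u(t)-E(t-t_0)u(t_0)\|_2\lesssim\varepsilon^2\langle t_0\rangle^{-1+\delta}\qquad(t\ge t_0\ge0).\tag{24}$$
For $\nu=0$, $E$ is a unitary group on divergence-free fields. So $E(-t)u(t)$ converges in $L^2$ at the rate stated in (b).

For any $\nu$ and $1\le t_0\le t\le2t_0$, interpolating (24) with (16) gives
$$\|u(t)-E(t-t_0)u(t_0)\|_{H^{10}}\lesssim\varepsilon t_0^{\delta-1/11}.$$
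The operator $E$ is a contraction on $H^{10}$, and $\delta<1/11$. Summing over dyadic $t_0$ completes the proof of (a).

### Step 5. The inviscid limit

Let $\nu>0$. The difference $z=u^\nu-u^0$ satisfies
$$\mathcal Lz+N(u^\nu,z)=\nu\Delta u^0-N(z,u^0),\qquad z(0)=0.$$
By (a), for small $\varepsilon_0$,
$$\frac d{dt}\|z\|_2\le\frac{\|z\|_2}{2(1+t)}+C\varepsilon\nu.$$
Hence $\|z(t)\|_2\lesssim\varepsilon\nu t$. Also $\|(e^{\nu t\Delta}-1)u^0(t)\|_2\lesssim\varepsilon\nu t$.

Put $\tilde z=u^\nu-e^{\nu t\Delta}u^0$ and $t_0=\nu^{-1/2}$. For $t\le t_0$ we have shown that $\|\tilde z(t)\|_2\lesssim\varepsilon\nu^{1/2}$. For $t\ge t_0$, applying (24) to both solutions gives
$$\|\tilde z(t)-E(t-t_0)\tilde z(t_0)\|_2\lesssim\varepsilon^2\nu^{(1-\delta)/2},$$
where $E$ is the viscous propagator. This proves the $L^2$ bound in (c).

For $t\le t_0$ we have
$$\|z\|_\infty\lesssim\|z\|_2^{17/20}\|z\|_{H^{10}}^{3/20}\lesssim\varepsilon\nu^{17/40}.$$
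For $t\ge t_0$, part (a) gives $\|z\|_\infty\lesssim\varepsilon\nu^{1/2}$. This completes the proof of Theorem 1. ∎

## 6. Proofs of Corollary 2 and Proposition 3

*Proof of Corollary 2.* Let $\psi_R$ be a smooth cutoff to $\{\langle x\rangle\sim R\}$, for dyadic $R\ge1$. Then
$$\|\psi_Ru_0\|_{H^4}\lesssim\|\psi_Ru_0\|_2^{1-4/M}\|u_0\|_{H^M}^{4/M}\lesssim\varepsilon R^{-(1+\beta)(1-4/M)}.$$
The assumption on $M$ says that $(1+\beta)(1-4/M)>1$. Summing over $R$ gives $\|u_0\|_{X_\sigma}\lesssim\varepsilon$ for some $\sigma>1$. ∎

*Proof of Proposition 3.* Suppose such constants exist. For fixed $t$ and $\kappa\to0$, the solution with data $\kappa u_0$ equals $\kappa E(t)u_0+O(\kappa^2)$ in $H^2$, by (14) and Duhamel's formula. Hence
$$t\|E(t)u_0\|_\infty\le C\|u_0\|_*$$
for all divergence-free Schwartz $u_0$.

Fix an even, nonnegative, nonzero $\hat g\in C_c^\infty(\{1<|\xi_3|<2\})$. For real radial $\hat f\in C_c^\infty(\{|\xi_h|<1\})$, take
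$$u_0=\operatorname{curl}\big(f(x_h)g(x_3)e_2\big).$$
Then $\|u_0\|_*\lesssim\|\hat f\|_{H^1(\mathbb R^2)}$. On the spectrum of $u_0$, the multiplier $\mathbf 1_{\xi_3>0}\Pi_+(\xi)$ agrees with a fixed $C_c^\infty$ multiplier, which is bounded on $L^\infty$. Evaluating at $x=0$ gives
$$t\,\Big|\int_{\xi_3>0}e^{it\xi_3/|\xi|}\,\Pi_+(\xi)(\xi\times e_2)\,\hat f(\xi_h)\hat g(\xi_3)\,d\xi\Big|\lesssim\|\hat f\|_{H^1}.$$

For fixed $\xi_3$, the only critical point of the phase in $\xi_h$ is $0$. The critical value is $1$ and the Hessian is $-\xi_3^{-2}I$. By stationary phase, as $t\to\infty$ the left side tends to
$$2\pi\,|\Pi_+(e_3)e_1|\,|\hat f(0)|\int_1^2\xi_3^3\,\hat g(\xi_3)\,d\xi_3,$$
which is a positive constant times $|\hat f(0)|$. Thus $|\hat f(0)|\lesssim\|\hat f\|_{H^1(\mathbb R^2)}$ for all such $\hat f$. This is false, as smooth truncations of $\log\log(1/|\xi_h|)$ show. ∎
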